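# The oracle complexity of convex minimization in an arbitrary geometry

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for every convex domain and every norm, the sequential fat-shattering dimension is a lower bound on the oracle complexity of deterministic convex minimization, up to subpolynomial factors. The bound holds for every modulus of smoothness. We also give a single method, independent of the modulus, that matches it whenever the sequential fat-shattering scale decays like $n^{-a}$ with $a\le 1$. In a cumulative sense the two bounds match with no decay assumption. Consequently, the optimal exponent on the unit ball of a reflexive Banach space is determined by martingale cotype, and Sridharan's conjecture that ordinary fat-shattering determines oracle complexity is false.

## 1. Introduction

### Setting

Let $E$ be a real normed space with dual unit ball $B^*$. Let $X\subset E$ be a bounded convex set of diameter $R>0$. No relation between $X$ and the norm is assumed.

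Nesterov [N] measures the smoothness of a convex function by its *global curvature bound*
$$\mu_f(t)=\sup_{\|x-y\|\le t,\ 0<\alpha<1}\frac{\alpha f(x)+(1-\alpha)f(y)-f(\alpha x+(1-\alpha)y)}{\alpha(1-\alpha)} .$$
He shows that $\mu_f(t)/t$ is nondecreasing and $\mu_f(t)/t^2$ is nonincreasing. Call any positive function $\omega$ with these two properties a *modulus*. The moduli $t^{1+\nu}$, $0\le\nu\le1$, correspond to the Hölder classes.

Fix an oracle that returns at least a value and a subgradient. We assume it is *local*: its answer at $x$ depends only on $f$ near $x$. A method makes $N$ queries anywhere in $E$ and outputs $\hat x\in X$. Let $\mathrm{Err}_N(\omega)$ be the minimax value of $f(\hat x)-\inf_X f$, over deterministic methods and continuous convex $f:E\to\mathbb R$ with $\mu_f\le\omega$. Define the *effective radius* $r_N(\omega)$ by
$$\mathrm{Err}_N(\omega)=N\,\omega\big(r_N(\omega)/N\big).$$
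Thus the error is $r_N$ for $\omega(t)=t$ and $r_N^2/N$ for $\omega(t)=t^2$.

A *$\gamma$-tree of depth $n$* in a set $K$ consists of points $y_\sigma\in K$ for $\sigma\in\{\pm1\}^n$, together with $g_v\in B^*$ and $a_v\in\mathbb R$ for all shorter sign strings $v$, such that
$$\sigma_t\big(g_v(y_\sigma)-a_v\big)\ge\gamma/2\qquad\text{for } v=(\sigma_1,\dots,\sigma_{t-1}).$$
The largest depth $D_\gamma(K)$ is the *sequential fat-shattering dimension* [RST]. Ordinary fat-shattering requires $g_v$ and $a_v$ to depend only on the length of $v$. Put
$$\delta_n=\sup\{\gamma: D_\gamma(X)\ge n\},\qquad S_n=\delta_1+\dots+\delta_n .$$
Note that $\delta_1=R$.

### Previous work

For $\ell_p$ balls with the $\ell_p$ norm, the Hölder rates are classical [NY, GN]. Guzmán [G] asked for the rates on $\ell_p$ balls with the $\ell_q$ norm. This was settled in 2026 [BGMM, MG, MBGM]; see also [L+].

Nesterov's universal method [N] gives $r_N(\omega)\lesssim\sqrt{D/N}$ for every modulus, where $D$ is the range of a 1-strongly convex prox-function. This is optimal on high-dimensional Euclidean balls but not in general.

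For general geometries there was a gap, already for Lipschitz functions:

- Srebro and Sridharan [SS] bounded the complexity from below by the *ordinary* fat-shattering dimension. Sridharan [S, §10.1.2] conjectured that this bound is tight.
- Bullins, Guzmán, Martínez-Rubio and Molina [BGMM] bounded it from above in terms of the *sequential* dimension.

Sequential lower bounds were known for related online games [BGMM, MG]. In those games the adversary need not be consistent with a single convex function.

### Results

The letter $C$ denotes absolute constants. No bound depends on the dimension of $E$.

**Theorem 1 (lower bound).** Let $\Lambda_n=\exp\big(C\log^{7/8}(2nR/\delta_n)\big)$. For every modulus $\omega$,
$$r_N(\omega)\ge\delta_n/\Lambda_n\qquad\text{whenever } 1\le N\le n/\Lambda_n .$$

**Theorem 2 (universal method).** Let $X$ be weakly compact. For each $N$ there is a first-order method, depending only on $N$, $X$ and the norm, such that
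$$f(\hat x)-\min_Xf\le N\,\omega\big(C\log^3(2N)\,S_N/N^2\big)$$
for every modulus $\omega$ and every $f$ with $\mu_f\le\omega$. In particular, $r_N(\omega)\le C\log^3(2N)\,S_N/N$.

**Corollary 3 (characterization).** Let $X$ be weakly compact. Uniformly in $E$, $X$ and $\omega$,
$$R+\sum_{k\le N}r_k(\omega)=N^{\pm o(1)}\sum_{k\le N}\delta_k .$$
If $\delta_n=n^{-a+o(1)}$ with $0\le a\le1$, then for every modulus
$$\mathrm{Err}_N(\omega)=N^{1\pm o(1)}\,\omega(\delta_N/N).$$

**Corollary 4 (Banach spaces).** Let $X$ be the unit ball of an infinite-dimensional reflexive space. Let $q\in[2,\infty]$ be the infimum of its martingale cotypes. Then, for $0\le\nu\le 1$,
$$\sup\{e:\mathrm{Err}_N(t^{1+\nu})=O(N^{-e})\}=\nu+\frac{1+\nu}{q}.$$

**Corollary 5 (Sridharan's conjecture is false).** For each $n$ there is a symmetric convex body of diameter 2 whose ordinary fat-shattering dimension is at most $16/\gamma^2$ at every scale $\gamma$, but on which Lipschitz minimization to accuracy $n^{-o(1)}$ needs $n^{1-o(1)}$ queries.

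Only a logarithmic failure of the conjecture, in low dimension, had been noted before [BGMM].

These results have three limitations. Theorem 1 concerns deterministic methods. If $\delta_n$ decays faster than $1/n$, both theorems hold but they do not match pointwise. The method of Theorem 2 is not claimed to be computationally efficient.

### Idea of the lower bound

An adversary can walk down a tree and answer each query $x_s$ with an affine cut $\varphi_s$. But to build one convex function it must leave its earlier answers unchanged, so it needs $\varphi_s(x_t)\le\varphi_t(x_t)$ for $t<s$. With a shattered set this is achieved by reordering the functionals. A tree cannot be reordered.

We instead add a correction to each cut. Section 3 constructs these corrections from an inequality for martingales with few states. Their price depends on how large the cuts are at the successive barycenters of the candidate solutions. Sections 4 and 5 show how to keep the cuts bounded at all these barycenters. Section 6 combines the two constructions.

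## 2. Reduction to a sequence of cuts

In Sections 2–6 we normalize $R=1$ and $0\in X$, and put
$$L=\lceil\log_2(2n/\delta_n)\rceil,\qquad \Lambda=2^{L^{7/8}} .$$
We may assume that $L$ exceeds any fixed constant, since otherwise Theorem 1 is vacuous for large $C$.

**Proposition 6.** Let $T\le n/\Lambda^4$. Suppose that each $x_s\in E$ is a given function of $\varphi_1,\dots,\varphi_{s-1}$. Then there are 1-Lipschitz affine functions $\varphi_1,\dots,\varphi_T$ and a point $y\in X$ such that
$$\varphi_s(x_t)\le\varphi_t(x_t)\quad(t<s),\qquad \varphi_s(x_s)\ge\delta_n/\Lambda,\qquad \varphi_s(y)\le0 .$$

**Proof of Theorem 1.** We use offsets and local smoothing, as in [GN]. Let $T=N+1$, $\tau=\delta_n/(4T\Lambda)$ and $q=1+1/L$. Define
$$f_s(x)=\frac{\omega(\tau)}{4L\tau}\,\max_p\Big[\sum_{t\le s}p_t\big(\varphi_t(x)-2\tau(t-1)\big)-\frac\tau2\|p\|_q^2\Big],$$
where $p$ ranges over probability vectors.

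The function $\frac12\|p\|_q^2$ is $(q-1)$-strongly convex in $\ell_q$, and $\|p\|_1\le2\|p\|_q$ because $T\le2^L$. So the regularizer is $\tau/(4L)$-strongly convex in $\ell_1$. For $u=\|x-x'\|$ this gives
$$\|\nabla f_s(x)-\nabla f_s(x')\|_*\le\frac{\omega(\tau)}{\tau}\min(1,u/\tau)\le\frac{\omega(u)}u .$$
Integrating along segments gives $\mu_{f_s}\le\omega$, as in [N, Lemma 1].

The partial derivatives of $\frac12\|p\|_q^2$ lie in $[0,1]$. Hence a term lying more than $\tau$ below another term gets weight zero. By the first inequality of Proposition 6, $f_s=f_t$ near $x_t$ whenever $t\le s$.

Let $x_s$ be the $s$-th point produced by the method on $f_{s-1}$, so that $x_T$ is its output. By locality, $x_1,\dots,x_T$ is also its trajectory on $f_T$. Finally, $f_T(y)\le0$, while
$$f_T(x_T)\ge\frac{\omega(\tau)}{4L\tau}\Big(4T\tau-2\tau(T-1)-\frac\tau2\Big)\ge\frac{T\omega(\tau)}{2L}\ge N\omega\Big(\frac{\tau}{2L}\Big).$$
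Thus $r_N(\omega)\ge\delta_n/(16L\Lambda)$. ∎

## 3. Martingales with few states, and corrections

Let $\xi_0,\dots,\xi_J$ be a Markov chain with a deterministic start and at most $2^L$ states. It need not be time-homogeneous. Let $z$ map the states into a finite-dimensional normed space, and put $Z_t=\mathbb E[z(\xi_J)\mid\xi_t]$. Define
$$\operatorname{len}_d(z)=\sum_{t<J}\mathbb E\Big[\inf_{\dim A\le d}\mathbb E\big[\operatorname{dist}(Z_{t+1},A)\mid\xi_t\big]\Big],$$
where $A$ ranges over linear subspaces. This is the length of the martingale when $d$ predictable directions are free at each step.

**Lemma 7.** If $J=k^i$ with integers $k\ge 2$ and $i\ge 0$, then
$$\operatorname{len}_{i^2(k+1)}(z)\le\sqrt k\,(5L)^i\,\mathbb E\|Z_J\|.$$
In a Hilbert space, $\operatorname{len}_{i(k+1)}(z)\le(5L)^i\,\mathbb E\|Z_J\|$.

**Proof.** We have $\operatorname{len}_{d+d'}(z+z')\le\operatorname{len}_d(z)+\operatorname{len}_{d'}(z')$. Also, $\operatorname{len}_d$ does not increase under linear contractions, and it vanishes if $z$ takes values in a $d$-dimensional subspace. We prove both claims by induction on $i$. The case $i=0$ is trivial.

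We may assume $\|Z_J\|=1$ surely. To see this, scale so that $\mathbb E\|Z_J\|=1$ and put $m_t=\mathbb E[\|Z_J\|\mid\xi_t]$. Multiply the transition probabilities by $m_{t+1}/m_t$. For the new chain, $Z_t/m_t$ is a martingale whose terminal value has norm one. Its $\operatorname{len}_d$ is unchanged, because $\operatorname{dist}(\cdot,A)$ is homogeneous.

Cut time into $k$ windows of length $k^{i-1}$. For a window $[a,a']$, let $p$ and $p'$ be the laws of $\xi_J$ given $\xi_a$ and given $\xi_{a'}$. Write
$$p'/p-1=u=u'+u'',\qquad u'=u\mathbf 1_{|u|\le1},\quad u''=u\mathbf 1_{u>1}.$$
Let $\Phi v=\mathbb E_p[vz]$. Then $\|\Phi v\|\le\|v\|_{L^1(p)}\le\|v\|_{L^2(p)}$, and
$$Z_{a'}=Z_a+\Phi u'+\Phi u''. \tag{1}$$

The expected relative entropies $\mathbb E\,\mathrm{KL}(p'\|p)$ of the windows sum to the entropy of $\xi_J$, which is at most $L$. Pointwise, $(1+u)\ln(1+u)-u\ge(u'^2+u'')/3$. Together with Cauchy–Schwarz, this gives
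$$\sum_{\rm windows}\mathbb E\|u''\|_{L^1(p)}\le3L,\qquad\sum_{\rm windows}\mathbb E\|u'\|_{L^2(p)}\le\sqrt{3kL}. \tag{2}$$
The quantity $\operatorname{len}_d$ is the sum of the expected corresponding quantities for the windows, conditioned on their initial states. Given $\xi_a$, each term of (1) is a function of $\xi_{a'}$, so the induction hypothesis applies to it.

*Hilbert case.* The operator $\Phi$ on $L^2(p)$ has Hilbert–Schmidt norm 1. So some orthogonal projection $P$ of rank at most $k$ satisfies $\|(I-P)\Phi\|\le k^{-1/2}$. The part $Z_a+P\Phi u'$ lies in a subspace of dimension at most $k+1$ determined by $\xi_a$. Apply induction to the remainder. By (2), the total is at most
$$(5L)^{i-1}\big(\sqrt{3L}+3L\big)\le(5L)^i .$$

*General case.* Apply the Hilbert bound to $u'\in L^2(p)$ and the general bound to $\Phi u''$. This uses $1+(i-1)(k+1)+(i-1)^2(k+1)\le i^2(k+1)$ dimensions. The total is at most
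$$(5L)^{i-1}\big(\sqrt{3kL}+3L\sqrt k\big)\le\sqrt k\,(5L)^i. \qquad∎$$

Now suppose $T\le k^i$ and $2T\le2^L$. Put $d_0=i^2(k+1)$ and $\Theta=\sqrt k\,(5L)^i$. Given $\rho>0$ and points $c_1,c_2,\dots$, define the norms
$$\|x\|_s=\sup\{g(x):g\in B^*,\ |g(c_t)|\le3\rho\text{ for all }t<s\},$$
and write $\operatorname{dist}_s$ for the corresponding distances.

**Lemma 8 (corrections).** Let $0<\kappa\le1/\Theta$. Suppose pairs $(x_s,c_s)\in E^2$, $s\le T$, arrive one at a time. On the arrival of the $s$-th pair, one can choose a 1-Lipschitz affine function $\chi_s$ and a subspace $A_s$ of dimension at most $Ld_0$ such that
$$\chi_s(c_s)\le0,\qquad\chi_s(x_s)\ge-4\kappa\Theta\rho,\qquad\chi_s(x_t)\le\chi_t(x_t)-\tfrac\kappa2\operatorname{dist}_s(x_t,A_s)\quad(t<s).$$

**Proof.** Consider the vectors $(\operatorname{dist}_s(x_t,A))_{t<s}$, where $A$ is a subspace of $\operatorname{span}\{x_t,c_t:t\le s\}$ of dimension at most $d_0$. Their convex hull $\mathcal U_s$ is compact. Define recursively
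$$h_s=\min_\lambda\max_{\alpha\in\mathcal U_s}\Big[\sum_{1\le t<s}\lambda_t(h_t-\kappa\alpha_t)+\Big\|x_s-\lambda_0c_s-\sum_{1\le t<s}\lambda_tx_t\Big\|\Big], \tag{3}$$
where $\lambda=(\lambda_0,\dots,\lambda_{s-1})$ is a probability vector.

Write the norm as a maximum over $g\in B^*$ and apply the minimax theorem to obtain an optimal pair $(\alpha,g)$. Set $\chi_s(x)=h_s+g(x-x_s)$. Testing the vertices of the simplex gives
$$\chi_s(c_s)\le0,\qquad\chi_s(x_t)\le h_t-\kappa\alpha_t .$$

The vector $\alpha$ is an average over a random subspace. Take the sum of $L$ independent copies of that subspace. By Markov's inequality, its distance from $x_t$ exceeds $2\alpha_t$ with probability at most $2^{-L}$. So some outcome $A_s$ works for all $t<s$.

It remains to bound $h_s$ from below. Let $\lambda^t$ be a minimizer in (3) at time $t$, and let $e_t$ be the vector inside the norm. Put
$$m_t=\min_A\sum_{1\le u<t}\lambda^t_u\operatorname{dist}_t(x_u,A).$$
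Consider the walk that moves from $t$ to $u$ with probability $\lambda_u^t$ and stops with probability $\lambda_0^t$. Let $\pi(s,t)$ be the probability that it visits $t$ when started at $s$. Put $z_t=e_t+\lambda^t_0c_t$. Unrolling the recursions gives
$$h_s=\sum_t\pi(s,t)\big(\|e_t\|-\kappa m_t\big),\qquad x_s=\sum_t\pi(s,t)z_t. \tag{4}$$

Define $w_t=\|e_t\|+3\rho\lambda_0^t+\rho/T$ and $W_t=\sum_u\pi(t,u)w_u$. Then $\|z_u\|_t\le w_u$ for $u<t$. Since $\sum_t\pi(s,t)\lambda_0^t=1$,
$$W_s\le\sum_t\pi(s,t)\|e_t\|+4\rho. \tag{5}$$

Now form a second chain, started at $s$. From $t$ it moves to $u<t$ with probability $\lambda^t_uW_u/W_t$, and to a new absorbing state $t^\dagger$ with probability $w_t/W_t$. This chain has at most $2T$ states and is absorbed within $T$ steps. It visits $t$ with probability $\pi(s,t)W_t/W_s$. Its absorption law from $u$ is the vector $q_u\in\ell_1^s$ with $q_u(v)=\pi(u,v)w_v/W_u$.

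The map $P_tq=\sum_{v<t}q(v)z_v/w_v$ is a contraction from $\ell_1^s$ to $(E,\|\cdot\|_t)$. By (4), $x_u=W_uP_tq_u$ for $u<t$. Hence
$$m_t\le W_t\inf_{A\subset\ell_1^s,\ \dim A\le d_0}\ \sum_{1\le u<t}\frac{\lambda^t_uW_u}{W_t}\operatorname{dist}_{\ell_1}(q_u,A).$$
Apply Lemma 7 to the second chain, with $z(t^\dagger)$ the $t$-th unit vector. It gives $\sum_t\pi(s,t)m_t\le\Theta W_s$. Combining this with (4), (5) and $\kappa\Theta\le1$ yields $h_s\ge-4\kappa\Theta\rho$. ∎

## 4. Rich sets

In this section and the next, sets of points are finite subsets of $X$. Put $\theta=2^{-L}$. We use three notions.

- A subset $K'\subset K$ has *cost* $\log_2(|K|/|K'|)$.
- A functional $g$ *$(\gamma,p)$-splits* $K$ if there are $K^+,K^-\subset K$, each of size at least $p|K|$, with $g(y^+)-g(y^-)\ge\gamma$ for all $y^\pm\in K^\pm$.
- $K$ is *$(m,\gamma)$-rich* for a family $G$ if every subset of cost at most $m$ is $(\gamma,\theta)$-split by a member of $G$.

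For $p\le1/2$, the definition of a median gives:

**(M)** If $g$ does not $(\gamma,p)$-split $K$, then fewer than $2p|K|$ points have a $g$-value at distance at least $\gamma$ from the median.

**Lemma 9.** Place disjoint sets of equal size at the leaves of a complete binary tree of depth $h\le2^{L-1}$. Suppose that at each node some $g\in G$ separates the points below the two children by a gap $\gamma$. Then the union of the sets is $(h-1,\gamma)$-rich for $G$.

**Proof.** Let $K'$ have cost at most $h-1$. No leaf holds more than half of $K'$. Starting at the root, always follow the child holding more of $K'$. The $h$ rejected children together hold at least half of $K'$. So one of them holds at least $|K'|/(2h)\ge\theta|K'|$ points, and its sibling holds at least as many. ∎

**Lemma 10.** Let $m$ be an integer with $1\le m<2^{L-1}$. Suppose $K$ is $(4Lm,\gamma)$-rich for $G\subset G_1+G_2$. Then some subset of cost at most $4Lm$ is $(m,\gamma/4)$-rich for $G_1$ or for $G_2$.

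**Proof.** Suppose $g_1+g_2$ $(\gamma,\theta)$-splits a set. Then $g_1$ or $g_2$ must $(\gamma/4,\theta/4)$-split it. Otherwise, by (M), the values of $g_1+g_2$ lie in an open interval of length $\gamma$, apart from a fraction of points smaller than $\theta$.

Split repeatedly to obtain a tree of sets of depth $2m+1$. Its leaves have cost at most $(2m+1)(L+2)\le4Lm$. Color each node by the family used there.

A two-colored tree of depth $p+p'-1$ contains a subtree of depth $p$ in the first color or one of depth $p'$ in the second. This standard fact follows by induction, applied to the two children of the root. So there is a monochromatic subtree of depth $m+1$. Trim its leaf sets to equal size and apply Lemma 9. ∎

**Lemma 11 (small cuts).** Let $H\subset B^*$ be finite, let $F$ be a subspace of dimension at most $d$, and put $H_F=\operatorname{absconv}(H)\cap F^\perp$. Let $x_1,\dots,x_T\in E$ with $2T\le2^L$, and let $0<\eta\le1$. Suppose $K$ is $(b_0,\gamma)$-rich for $H$, where
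$$b_0=\lceil d\log_2(1+2d/\gamma)\rceil+L\lceil2L/\eta^2\rceil .$$
Then there are $\psi\in H_F$ and a subset $K'$ of cost at most $b_0$ such that
$$\psi\le-\frac{\gamma}{8d+8}\ \text{ on }K',\qquad|\psi(x_t)|\le\eta\max_{h\in H_F}|h(x_t)|\ \text{ for all }t.$$

**Proof.** Choose at most $d$ members $g_i\in H$ whose restrictions to $F$ form a basis of maximal volume for the span of $H|_F$. Every $g\in H$ then agrees on $F$ with some $\sum\alpha_ig_i$, where $|\alpha_i|\le1$.

By pigeonhole, pass to a subset of cost at most $d\log_2(1+2d/\gamma)$ on which each $g_i$ varies by at most $\gamma/(2d)$. Inside it, a split by $g$ with gap $\gamma$ is also a split by
$$\Big(g-\sum\alpha_ig_i\Big)\Big/(d+1)\in H_F$$
with gap $4\Delta$, where $\Delta=\gamma/(8d+8)$.

Use these splits to build a tree of sets of depth $m=\lceil2L/\eta^2\rceil$. At each node $v$ we have $h_v\in H_F$ and a threshold $a_v$, with $\pm(h_v-a_v)\ge2\Delta$ on the two children.

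If some $|a_v|>\Delta/\eta$, take $\psi=-\eta\operatorname{sign}(a_v)h_v$, and let $K'$ be the child on the side of $a_v$ away from zero.

Otherwise, follow a uniformly random path $\sigma$, and let $h_l,a_l$ be the data at its $l$-th node. Put $\psi=-\frac1m\sum_l\sigma_lh_l$. By Azuma's inequality, the required bounds on $|\psi(x_t)|$ and the bound $|\frac1m\sum_l\sigma_la_l|\le\Delta$ all hold, except with probability at most $2(T+1)e^{-L}<1$. On the leaf of a successful path, $\psi\le-2\Delta+\Delta=-\Delta$. ∎

## 5. Keeping the cuts bounded on all centers

A hidden point $Y$ is uniform on a finite set, the initial *cell*. A *move* lists disjoint subsets of the current cell that cover all but at most a fraction $\theta$ of it. The subset containing $Y$ becomes the new cell. If there is none, the move *fails*. The cost of a move is the largest cost of a listed subset.

All decisions are deterministic functions of the cells seen so far. Hence, given the history, $Y$ is uniform on the current cell. Greedy removal of subsets gives the following principle.

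**(E)** Suppose every subset of the cell of cost at most $L$ contains a suitable subset of relative cost at most $c$. Then there is a move of cost at most $c+L$ that lists only suitable subsets.

Fix integers $k,\beta\ge2$ and $b\ge L$, and a number $\rho\ge2^{-L}$. Put $Q=4L\beta$. Each *round* of the game has two steps.

1. The Player makes any number of moves, and then presents a finite family $H\subset B^*$ and a point $a\in E$.
2. The Opponent makes one move of cost at most $b$. The Opponent may then name a *center* $c\in X$, provided the new cell is *concentrated* at $c$. This means that, for every $g\in B^*$, at most a fraction $2^{-Q}$ of its points $y$ have $|g(y-c)|>\rho$.

A presentation is *$\gamma$-good* if:

- **(P1)** the cell is $(b,\gamma)$-rich for $H$;
- **(P2)** every $h\in\operatorname{absconv}(H)$ with $h(a)=0$ satisfies $|h(c)|\le3\rho$ at every center named so far.

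**Lemma 12.** Let $i,j\ge0$ be integers with $m:=b(10kL)^{i+j}\le2^L$. Let $K$ be $(m,\gamma)$-rich for a family $G\subset B^*$ with $\log_2|G|\le3L\beta^{j+1}$.

Then $K$ has a subset $K'$ of cost at most $m$ from which the Player has a strategy for $k^i$ rounds with the following guarantee. Against any Opponent, with probability at least $1-(3k)^i\theta$:

- no move fails, and the final cell has cost at most $m$ in $K'$;
- every presentation is $8^{-i-j}\gamma$-good and has $H\subset\operatorname{absconv}(G)$.

**Proof.** *A preliminary estimate.* Say that $g\in B^*$ *marks* the first center. Afterwards it marks each center $c$ with $|g(c-c')|>2\rho$, where $c'$ is the last center it marked.

Condition on the history when $c'$ is marked. If $g$ marks a further center, then at least half of the cell at that time lies in the set $\{y:|g(y-c')|>\rho\}$. This set has conditional probability at most $2^{-Q}$. So a further mark has probability at most $2^{1-Q}$.

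It follows that $g$ marks more than $\beta^j$ centers with probability at most $2^{-(Q-1)\beta^j}$. A union bound gives, for any pair of strategies,
$$\Pr\big[\text{some }g\in G\text{ marks more than }\beta^j\text{ centers}\big]\le2^{-(L\beta-1)\beta^j}\le\theta. \tag{6}$$

We now use induction on $i+j$.

*Base cases.* If $i=0$ or $j=0$, take $K'=K$. The Player makes no moves and always presents $H=G$, with $a$ the first center (or $0$ if there is none yet). Property (P1) and the cost bound hold because $k^ib\le m$.

If $i=0$, (P2) is vacuous and the failure probability is at most $\theta$. If $j=0$ and $i\ge 1$, then outside the event in (6) we have $|g(c-a)|\le2\rho$ for all $g\in G$ and all centers $c$. This gives (P2), and the failure probability is at most $(k^i+1)\theta\le(3k)^i\theta$.

*Induction step.* Let $i,j\ge1$ and $m'=m/(10kL)$. Suppose first that the following holds:

**(∗)** Some subset of $K$ of cost at most $m/2$ is $(m',\gamma/8)$-rich for a family $G'\subset G$ with $\log_2|G'|\le3L\beta^j$.

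Then we apply the case $(i,j-1)$ to that subset, and we are done.

Suppose now that (∗) fails. Take $K'=K$ and play $k$ phases of $k^{i-1}$ rounds each. Each phase will cost at most $5Lm'$, so all sets considered have cost at most $5kLm'=m/2$ in $K$.

At the start of a phase, define the *pattern* of $g\in G$ to be the list of centers $c$ it has marked, together with the integers $\lfloor g(c)/\rho\rfloor$. There are at most $2^L$ centers, and $|g(c)|\le1$. So, outside the event in (6), there are at most $2^{3L\beta^j}$ patterns. Two functionals with the same pattern differ by at most $5\rho$ at every center named so far.

Choose one representative for each pattern, and write $\bar g$ for the representative of $g$. Put
$$G_1=\{g-\bar g:g\in G\},\qquad G_2=\{\bar g:g\in G\}.$$

Take any subset of the current cell of cost at most $L$. It is $(4Lm',\gamma)$-rich for $G$. By Lemma 10, it has a subset of cost at most $4Lm'$ that is $(m',\gamma/4)$-rich for $G_1$ or for $G_2$. The second alternative would give (∗). So this subset is $(m',\gamma/8)$-rich for $\frac12G_1\subset\operatorname{absconv}(G)$.

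Since $|G_1|\le|G|$, the case $(i-1,j)$ provides a further subset, of cost at most $m'$, with a strategy for $k^{i-1}$ rounds. By (E), the Player moves to such a subset and then follows its strategy. The phase costs at most $L+4Lm'+2m'\le5Lm'$, as promised.

Induction gives (P1), and it gives (P2) for the centers of the current phase. At earlier centers, every member of $\operatorname{absconv}(\frac12G_1)$ is bounded by $5\rho/2$, so (P2) holds there too. The total failure probability is at most
$$\theta+k\big(\theta+(3k)^{i-1}\theta\big)\le(3k)^i\theta. \qquad∎$$

## 6. Proof of Proposition 6

**Choosing a scale.** Put $\Gamma=2^{L^{3/4}}$. Start with the leaf set $K$ of an $\varepsilon$-tree of depth $n'=n$, where $\varepsilon=\delta_n/2\ge2^{-L}$.

As long as $D_{\Lambda\varepsilon}(K)>n'/\Gamma$, replace $K$ by the leaf set of a deepest $\Lambda\varepsilon$-tree in $K$, and update $\varepsilon$ and $n'$. Gaps cannot exceed 1, so this happens at most $L^{1/8}$ times. At the end,
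$$\varepsilon\ge\delta_n/2,\qquad n/\Lambda\le n'\le n,\qquad D:=D_{\Lambda\varepsilon}(K)\le n'/\Gamma .$$
Let $G$ be the set of functionals of the final tree. By Lemma 9, $K$ is $(n'-1,\varepsilon)$-rich for $G$.

**Parameters.** Set
$$k=2^{\lceil L^{1/3}\rceil},\quad\beta=2^{\lceil L^{2/3}\rceil},\quad i=\lceil\log_k3T\rceil,\quad j=\lceil L^{1/3}\rceil,\quad\rho=3\Lambda\varepsilon .$$
With $d_0$ and $\Theta$ as in Section 3, set
$$\gamma=8^{-i-j}\varepsilon,\quad d=Ld_0+2,\quad\Delta=\frac{\gamma}{8d+8},\quad\kappa=\frac{\Delta}{16\Theta\rho},\quad\eta=\frac\kappa2 .$$
Finally, let $M=\lfloor D/T\rfloor+1$ and $b=2Q(M+1)+L+b_0$, with $b_0$ as in Lemma 11.

Write $\Omega$ for factors of size $2^{O(L^{2/3}\log L)}$. Since $i+j=O(L^{2/3})$, we have $\Delta\ge\varepsilon/\Omega\ge 2^{-2L}$ and $1/\eta\le\Omega\Lambda$. Hence $b\le\Omega(D/T+\Lambda^2)$. Using $k^i\le3kT$ and $T\le n'/\Lambda^3$, we get
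$$b(10kL)^{i+j}\le\Omega\,(D+T\Lambda^2)\le\Omega\,(n'/\Gamma+n'/\Lambda)\le n'-1 .$$
Also $\log_2|G|\le n\le\beta^j$. So Lemma 12 gives the Player a strategy for at least $3T$ rounds, with $\gamma$-good presentations and failure probability at most $(3k)^i\theta<1$.

We act as the Opponent. Suppose $\varphi_1,\dots,\varphi_{s-1}$ have been defined, so that $x_s$ is known. We construct $\varphi_s$ in two stages. Each move is obtained from (E), so we describe how to find a suitable subset of any given subset of cost at most $L$.

**Stage 1: a center and a correction.** As long as some $g\in B^*$ $(\rho/3,2^{-2Q})$-splits the set, pass to a side on which $D_{\rho/3}$ is smaller. Such a side exists, since otherwise the two sides would form a deeper tree. If this happens $M$ times, stop and call the resulting set a *drop*.

Otherwise we reach a set $P$ with no such split. Let $c_s$ be its barycenter. By (M), for each $g\in B^*$ the value $g(c_s)$ is within $\rho/3+2^{1-2Q}\le2\rho/3$ of the median. So $|g(y-c_s)|\le\rho$ for all but a fraction $2^{1-2Q}$ of the points of $P$.

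Obtain $\chi_s$ and $A_s$ from Lemma 8, and put
$$P'=\{y\in P:\chi_s(y)\le\Delta/4\}.$$
The function $\chi_s-\chi_s(c_s)$ has mean zero on $P$ and is at least $-1$ there. Since $\chi_s(c_s)\le0$, it follows that $|P'|\ge\Delta|P|/8$. As $2^{1-2Q}\cdot8/\Delta\le2^{-Q}$, the set $P'$ is concentrated at $c_s$.

By (E), there is a move whose outcomes are drops or sets of the form $P'$. Its cost is at most $L+2QM+\log_2(8/\Delta)\le b$. After a drop, repeat Stage 1 in the next round. Otherwise name the center $c_s$ and go to Stage 2.

**Stage 2: a cut.** Let $(H,a)$ be the presentation in the next round, and put $F=A_s+\operatorname{span}\{a,x_s\}$. By (P2), every $h\in H_F$ is bounded by $3\rho$ on all centers. It also vanishes on $A_s$. Therefore $|h(x_t)|\le\operatorname{dist}_s(x_t,A_s)$.

By (P1), Lemma 11 and (E), a move of cost at most $b$ produces $\psi_s\in B^*$ with
$$\psi_s\le-\Delta\text{ on the new cell},\qquad\psi_s(x_s)=0,\qquad|\psi_s(x_t)|\le\tfrac\kappa2\operatorname{dist}_s(x_t,A_s)\quad(t<s).$$
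Define
$$\varphi_s=\tfrac12\big(\chi_s+\psi_s+\tfrac34\Delta\big).$$

This function is 1-Lipschitz, and it has the three required properties:

- For $t<s$, Lemma 8 gives $\chi_s(x_t)+\psi_s(x_t)\le\chi_t(x_t)$. Hence $\varphi_s(x_t)\le\varphi_t(x_t)$.
- We have $\chi_s(x_s)\ge-4\kappa\Theta\rho=-\Delta/4$. Hence $\varphi_s(x_s)\ge\Delta/4\ge\delta_n/\Lambda$.
- On the new cell, $\chi_s\le\Delta/4$ and $\psi_s\le-\Delta$. Hence $\varphi_s\le0$ there.

**Counting rounds.** Each drop lowers $D_{\rho/3}$ of the cell by at least $M>D/T$, so there are fewer than $T$ drops. Thus $3T$ rounds suffice to define $\varphi_1,\dots,\varphi_T$. The play succeeds with positive probability. Take any successful play and let $y=Y$. This proves Proposition 6 and completes the proof of Theorem 1. ∎

## 7. The universal method

Let $X$ be weakly compact. An *$r$-cut at $v$* replaces a set $K$ by $K\cap\{g\le g(v)-r\}$ for some $g\in B^*$. The next lemma is a cutting-plane form of the Lipschitz upper bound of [BGMM]. We give a direct proof, using the experts of [BPS].

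**Lemma 13.** Let $r=25\log_2(2n+1)\,S_n/n$. There is an adaptive rule for choosing points $v\in X$ such that any $n$ successive $r$-cuts at these points reduce $X$ to the empty set.

**Proof.** Call a set *$0$-resistant* if it is nonempty. Call it *$(j+1)$-resistant* if, at every $v\in X$, some $r$-cut leaves it $j$-resistant. The rule exists unless $X$ is $n$-resistant, so suppose that it is.

Let $K$ be $(j+1)$-resistant. Consider the 1-Lipschitz affine functions $\varphi$ for which $K\cap\{\varphi\le0\}$ is $j$-resistant. The sets $\{\varphi>r/2\}$ form a weakly open cover of $X$. Compactness and the minimax theorem give a finitely supported distribution on these functions with $\mathbb E\varphi\ge r/2$ throughout $X$.

Starting from $X$, run $n$ steps. At each step, draw two independent functions from the current distribution, and cut with one of them, chosen by a fair coin. Call the unused function $\varphi'_t$. Choose $y$ in the final set, depending only on the cuts used. Then $\mathbb E\sum_t\varphi_t'(y)\ge nr/2$.

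Put $Z(\alpha)=\#\{t:\varphi_t'(y)\ge\alpha\}$ and $\alpha_p=2^pr/4$. Every real $u$ satisfies $u\le r/4+\sum_{p\ge0}\alpha_p\mathbf 1_{u\ge\alpha_p}$, so
$$nr/4\le\sum_{p\ge0}\alpha_p\,\mathbb EZ(\alpha_p). \tag{7}$$

Fix $\alpha$ and let $D=D_\alpha(X)$. We claim that
$$\mathbb EZ(\alpha)\le3\log_2(2n+1)\min(n,D). \tag{8}$$
This is clear if $D\ge n$. If $D=0$, then $Z(\alpha)=0$, because each function drawn is nonpositive somewhere on $X$. So assume $1\le D<n$.

We use predictors that label each of the $2n$ functions, in order, as *low* ($\varphi\le0$) or *high* ($\varphi\ge\alpha$). A predictor keeps a set $V$, initially $X$. For at least one of the two labels, the part of $V$ with that label is empty or has smaller $D_\alpha$. The predictor normally announces the other label. At a prescribed set of at most $D$ positions, it announces this label instead and replaces $V$ by that part.

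There are at most $(2n+1)^D$ predictors. One of them is correct on every function for which $y$ has a label, since each correction keeps $y$ in $V$ and lowers $D_\alpha(V)$.

This predictor gives the two functions different labels in at least $Z(\alpha)$ steps, and each time the coin selects the one labelled low. For a fixed predictor, the coin does so on the first $z$ such occasions with probability at most $2^{-z}$. Thus $\Pr[Z(\alpha)\ge z]\le(2n+1)^D2^{-z}$, which gives (8).

Finally,
$$\sum_p\alpha_p\min\big(n,D_{\alpha_p}(X)\big)\le\sum_{k\le n}\ \sum_{p:\,\alpha_p\le\delta_k}\alpha_p\le2S_n .$$
So (7) and (8) give $nr\le24\log_2(2n+1)S_n$, a contradiction. ∎

**Proof of Theorem 2.** We use a level method [LNN, Lan] in which each query gives either descent or a deep cut. A related dichotomy is used in [MG, MBGM].

For any subgradient $g$ at $x$,
$$f(y)-f(x)-g(y-x)\le f(y)+f(2x-y)-2f(x)\le\tfrac12\mu_f(2\|y-x\|)\le2\omega(\|y-x\|). \tag{9}$$

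The method maintains a point $x\in X$ and a lower bound $\underline f\le\min_Xf$. To start, linearize $f$ at any point of $X$. Let $x$ minimize this linearization over $X$, and let $\underline f$ be the minimum value. By (9), the gap $\mathcal G=f(x)-\underline f$ is at most $2\omega(R)$.

Fix $n$, and take $r$ from Lemma 13. A *phase* fixes the level $\lambda=\underline f+\mathcal G/2$, restarts the rule of Lemma 13, and repeats the following steps.

1. Let $v$ be the current point of the rule. Query $z=(1-\frac1n)x+\frac1nv$. Let $l$ be the linearization of $f$ at $z$, and put $U=\{u\in X:l(u)\le\lambda\}$.
2. If some $u\in U$ has $\|u-v\|<r$, replace $x$ by $x^+=(1-\frac1n)x+\frac1nu$.
3. Otherwise, if $U\ne\emptyset$, choose by separation an $r$-cut at $v$ that retains $U$, and pass it to the rule.

If $U=\emptyset$ or $n$ cuts have been made, then $f>\lambda$ on $X$. In that case set $\underline f=\lambda$ and end the phase. Also end the phase after $2n$ executions of step 2. A phase uses at most $3n+1$ queries, including one to evaluate $f(x)$.

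In step 2 we have $\|x^+-z\|<r/n$. So (9) gives
$$f(x^+)-\lambda\le\big(1-\tfrac1n\big)\big(f(x)-\lambda\big)+2\omega(r/n).$$
However the phase ends, the new gap is at most
$$\tfrac12(1+e^{-2})\,\mathcal G+2n\omega(r/n)\le0.6\,\mathcal G+2n\omega(r/n).$$

Since $r\ge R/n$, we have $\omega(R)\le n^4\omega(r/n)$. After $O(\log2n)$ phases, the gap is therefore at most $6n\omega(r/n)$.

Choose $n$ to be a sufficiently small constant multiple of $N/\log(2N)$. Then the method uses at most $N$ queries, $6n\le N$, and $r/n\le C\log^3(2N)S_N/N^2$. For bounded $N$, the initialization alone suffices. The method never uses $\omega$. ∎

## 8. Proofs of the corollaries

**Corollary 3.** Summing Theorem 2 gives $R+\sum_{k\le N}r_k\le C\log^4(2N)S_N$.

Conversely, let $n\le N$ maximize $n\delta_n$. Then $n\delta_n\ge R$ and $S_N\le(1+\ln N)\,n\delta_n$. The first inequality gives $\Lambda_n\le\exp(C\log^{7/8}(2N))=N^{o(1)}$. If $n<\Lambda_n$, then $n\delta_n\le\Lambda_nR$. Otherwise, Theorem 1 gives $\sum_{k\le N}r_k\ge n\delta_n/(2\Lambda_n^2)$. This proves the first claim.

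For the second claim, $S_N/N=N^{-a+o(1)}$, and Theorem 1 applies with some $n=N^{1+o(1)}$. So $r_N(\omega)=N^{\pm o(1)}\delta_N$, and the growth properties of $\omega$ finish the proof. ∎

**Corollary 4.** Let $a=\sup\{a':\delta_n=O(n^{-a'})\}$. We first show that $a=1/q$.

Averaging the leaves of a $\gamma$-tree gives a martingale in $X$ whose increments have norm at least $\gamma/2$. So martingale cotype $q'$ implies $\delta_n=O(n^{-1/q'})$, and hence $a\ge1/q$. Dvoretzky's theorem gives $a\le1/2$.

Now let $0<a'<a$. We use three known facts.

- The sequential entropy bound of [RST] shows that the normalized sequential Rademacher complexity of the linear class is then $O(n^{-a'})$.
- That bound implies that $E^*$ has martingale type $p$ for every $1<p<1/(1-a')$ [SST, Theorem 4 and Lemma 5].
- Martingale type $p$ of $E^*$ is equivalent to martingale cotype $p/(p-1)$ of $E$ [P].

Hence $q\le1/a'$, and so $a=1/q$.

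Finally, $\mathrm{Err}_N(t^{1+\nu})=N^{-\nu}r_N^{1+\nu}$. Theorem 2 gives $r_N\le N^{-a+o(1)}$. Theorem 1, applied along a sequence with $\delta_n=n^{-a+o(1)}$, gives the reverse inequality for infinitely many $N$. ∎

**Corollary 5.** In $\ell_\infty^{2^n}$, let $X$ be the absolutely convex hull of the step vectors $\mathbf 1_{\{1,\dots,p\}}$, $1\le p\le2^n$. Binary search on $p$ gives $\delta_n\ge1$, so $\Lambda_n=n^{o(1)}$. Theorem 1 with $\omega(t)=t$ gives the query bound, and the functions constructed in its proof are 1-Lipschitz.

Suppose $g_1,\dots,g_m\in B^*$ are shattered at scale $\gamma$ in the ordinary sense. For independent random signs $\sigma_t$,
$$m\gamma/2\le\mathbb E\sup_{x\in X}\sum_t\sigma_tg_t(x).$$
The right side is convex in each $g_t$, so it is largest when all $g_t$ are signed coordinate functionals. After sorting these coordinates, the supremum is at most the largest absolute partial sum of an $m$-step simple random walk. By Doob's inequality its expectation is at most $2\sqrt m$. Hence $m\le16/\gamma^2$. ∎
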